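\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theorem]{Remarks}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}

\title[Universal boundary coefficients]{Universal boundary coefficients for varieties supporting a variation of Hodge structure}
\author{Claude}
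\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brunebarbe and Cadorel proved that $K_X+D$ is big when $X-D$ supports a variation of Hodge structure with generically immersive period map. We prove that $K_X+tD$ is already big for $t>4/5$, in every dimension and every rank. The bound becomes $2/3$ for unipotent monodromy and $5/6$ for orbifolds. These last two constants are optimal, and only varieties covered by modular curves attain them.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Brunebarbe and Cadorel \cite[Theorem 1.1]{BC}, which extends work of Zuo \cite{Zuo}, a variety with a generically immersive period map is of log-general type. The following result shows that a fixed fraction of the boundary is always enough.

\begin{theorem}\label{main}
Let $D=\sum D_i$ be a normal crossing divisor on a compact complex manifold $X$. Let $\bV$ be a complex polarized variation of Hodge structure on $X-D$ with generically immersive period map, and let $m_i\in\{1,2,\dots,\infty\}$ be the order of its local monodromy around $D_i$. Then
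\begin{enumerate}
\item $K_X+\sum_i\min\big(t,1-\frac1{m_i}\big)D_i$ is big for every $t>5/6$;
\item $K_X+tD$ is big for every $t>4/5$;
\item if the local monodromies are unipotent, $K_X+tD$ is big for every $t>2/3$.
\end{enumerate}
The constants in (1) and (3) are optimal in every dimension.
\end{theorem}

The hypotheses of (1) and (2) are exactly those of \cite{BC}. In particular the monodromy need not be discrete or quasi-unipotent, and $X$ need not be K\"ahler. Throughout, $t$ is a rational number.

\begin{rems}\label{remarks}
\begin{enumerate}
\item Combining \cite{BC} with the work of Hacon, McKernan and Xu \cite{HMX}, one finds an ineffective constant $t(n)<1$, depending on $n=\dim X$, such that $K_X+t(n)D$ is big. For general pairs the dependence on $n$ cannot be removed, even if $\Omega^1_X(\log D)$ is globally generated: for $n+2$ general hyperplanes in $\bP^n$ one needs $t>(n+1)/(n+2)$. Explicit bounds were known in special cases, such as ball quotients \cite{DD,BT}. The extensions of \cite{BC} in \cite{Deng,CDY,Rap} concern Picard hyperbolicity, more general local systems, and the bundles $\Omega^p_X(\log D)$. We add nothing here on the cotangent bundle.

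\item To see that (1) is optimal, take $\End(H^1)$ of the elliptic curve with invariant $j$ on the $j$-line. The orders are $2,3,\infty$, and for $t\geq 2/3$ the divisor has degree $t-5/6$. For (3), take $\End(H^1)$ of the Legendre family; the degree is $3t-2$. Products give examples in all dimensions.

\item We have not determined the best constant in (2). It is at least $7/10$. Indeed, the curves $y^2=x^5+a_2x^3+a_3x^2+a_4x+a_5$ define a generically immersive variation $\End(H^1)$ on the smooth locus of $\bP(2,3,4,5)$ minus the discriminant. The canonical class has degree $-14$ and the discriminant has degree $20$. On a log resolution, $K_X+tD$ is therefore not big for $t\leq 7/10$.
\end{enumerate}
\end{rems}

Mumford \cite{Mum} showed that sufficiently ramified covers of locally symmetric varieties are of general type, and Brunebarbe \cite{Bru} extended this to integral variations of Hodge structure. The required ramification turns out to be universal.

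\begin{cor}\label{covers}
In the situation of Theorem \ref{main}, let $\pi:X'\to X$ be a generically finite surjective map of compact complex manifolds of dimension $n$. Assume that every component of $\pi^*D$ has multiplicity at least $e$. If $e\geq 6$, then $X'$ is of general type and
\[\vol(K_{X'})\geq \deg\pi\cdot(1-5/e)^n\vol(K_X+D).\]
In the unipotent case the same holds for $e\geq4$, with $1-3/e$ in place of $1-5/e$.
\end{cor}

The Fermat curves show that the unipotent statement is sharp.\\

Theorem \ref{main} follows from a finer result, which identifies the extremal varieties and separates them from all others by a gap. Let $(M,M_\infty)$ be one of the following two modular curves with its cusps:
\begin{itemize}
\item \emph{level one}: $M$ is $\bP^1$ with orbifold points of orders $2$ and $3$ at $0$ and $1$, and $M_\infty=\{\infty\}$;
\item \emph{level two}: $M=\bP^1$ and $M_\infty=\{0,1,\infty\}$.
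\end{itemize}
If $D$ is a reduced divisor on a smooth orbifold $\cX$, a \emph{modular line} is an immersion of orbifolds $f:M\to\cX$ with trivial normal bundle such that $f^*D=M_\infty$. Its deformations cover a dense open subset of $\cX$.

\begin{theorem}\label{gap}
Let $X$ be a smooth projective variety, $\Delta=\sum(1-1/k_j)\Delta_j$ with integers $2\leq k_j\leq5$, and $D$ a divisor such that $D+\sum\Delta_j$ is reduced with simple normal crossings. Assume that its complement supports a generically immersive complex polarized variation of Hodge structure whose monodromy around $\Delta_j$ has order dividing $k_j$. Put
\[\tau=\inf\{t\geq0 \mid K_X+\Delta+tD \text{ is big}\}.\]
\begin{enumerate}
\item[(A)] If the orbifold $(X,\Delta)$ contains a modular line of level one, then $\tau=5/6$. Otherwise $\tau\leq4/5$.
\item[(B)] Suppose that $\Delta=0$ and that the local monodromies are unipotent. If $X$ contains a modular line of level two, then $\tau=2/3$. Otherwise $\tau\leq1/2$.
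\end{enumerate}
\end{theorem}

The proof takes \cite{BC} as an input and goes by induction on the dimension. As in \cite{HMX}, we run a minimal model program. We stop at the first step that is not trivial for the Griffiths line bundle, and apply the induction hypothesis to the limit variation on a boundary divisor. The normal bundle of this divisor is controlled by a version of Nori's weak Lefschetz theorem \cite{Nori}, which we prove by counting sections in the manner of Napier and Ramachandran \cite{NR}.

\section{Proofs}

\subsection{Preliminaries on variations of Hodge structure}

A \emph{variation} will mean a complex polarized variation of Hodge structure. On a quasi-projective manifold, we call it (quasi-)unipotent if its local monodromies in a normal crossing compactification are so. This property is stable under algebraic pull-back. Results stated in the literature for real variations apply to $\bV$ through $\bV\oplus\overline{\bV}$. For instance, a variation extends across a smooth divisor around which its monodromy is trivial \cite[\S4]{Sch}.

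Let $E$ be a simple normal crossing divisor on a smooth projective variety $W$, and $\bV$ a variation on $W-E$. If $\bV$ is unipotent, its Hodge filtration extends to subbundles $\bar F^p$ of the Deligne extension $\bar{\mathcal V}$, and the \emph{Griffiths class} is $\lambda(\bV)=\sum_pc_1(\bar F^p)$. If $\bV$ is quasi-unipotent, $\lambda(\bV)\in N^1(W)_\bQ$ is defined by descent from a Kawamata cover on which $\bV$ becomes unipotent. We use the following standard facts; see \cite{Sch,CKS}, \cite[\S5]{Kol85} and \cite[\S5]{FF}.
\begin{itemize}
\item The class $\lambda(\bV)$ is nef and commutes with pull-back by morphisms of normal crossing pairs.
\item It is big if and only if $\bV$ is generically immersive.
\item Let $\bV$ be unipotent and let $S$ be a component of $E$. Grade $\bar{\mathcal V}|_S$ by the monodromy weight filtration of the residue along $S$. The result, with the filtration induced by $\bar F^\bullet$, is the filtered Deligne extension of a unipotent variation $\bH$ on $S^\circ=S\setminus\overline{E-S}$. In particular $\lambda(\bV)|_S=\lambda(\bH)$.
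\end{itemize}

\begin{lem}\label{limit}
Let $\bV$ be quasi-unipotent and $S$ a component of $E$. There is a quasi-unipotent variation $\bV_S$ on $S^\circ$, unipotent if $\bV$ is, such that $\lambda(\bV_S)$ is a positive multiple of $\lambda(\bV)|_S$. Its construction is local near $S^\circ$ for the analytic topology.
\end{lem}

\begin{proof}
Locally, take a root of an equation of $S$ that makes the monodromy unipotent. The graded limit splits as $\bH=\bigoplus\bH_\zeta$ according to the eigenvalues $\zeta$ of the original monodromy. Changing the equation or its root changes the identification of each $\bH_\zeta$ by a scalar, so the variations $\End(\bH_\zeta)$ glue on $S^\circ$. With $r=\rk\bV$, put
\[\bV_S=\bigoplus_\zeta\End(\bH_\zeta)^{\oplus\, r!/\rk\bH_\zeta}.\]
On a Kawamata cover the $\bH_\zeta$ are globally defined and unipotent, and $\lambda(\End\bH_\zeta)=2\rk(\bH_\zeta)\lambda(\bH_\zeta)$. Hence $\lambda(\bV_S)=2\,r!\,\lambda(\bV)|_S$.
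\end{proof}

We need the theorem of \cite{BC} in the following form.

\begin{lem}\label{BCorb}
Let $\bV$ be a generically immersive variation on a dense Zariski-open subset of a normal projective variety $Y$, with monodromy group $\Gamma$. For a prime divisor $P\subset Y$, let $\sigma_P\in\Gamma$ be the local monodromy and $m_P$ its order. Then $K_Y+\sum(1-1/m_P)P$ is big. This remains true if one sums only over those $P$ for which $\sigma_P$ has infinitely many conjugates in $\Gamma$.
\end{lem}

\begin{proof}
By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup of finite index. Let $Y'\to Y$ be the associated normal finite cover. If $m_P<\infty$, it ramifies to order $m_P$ over $P$, and the local monodromy becomes trivial. So our divisor pulls back to $K_{Y'}+D'$, where $D'$ is the sum of the divisors with infinite monodromy. This is big: apply \cite[Theorem 1.1]{BC} to a log resolution and push forward.

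For the last assertion, let $G^0$ be the identity component of the Zariski closure of $\Gamma$, and $\Gamma^0=\Gamma\cap G^0$. On the finite cover defined by $\Gamma^0$ we have $\bV=\bigoplus\bV_a\otimes H_a$, where the $\bV_a$ are variations with distinct irreducible local systems and the $H_a$ are constant \cite[1.12--1.13]{Del}. The linear span of $\Gamma^0$ is $\bigoplus\End(\bV_a)$. Being $\Gamma$-invariant, it defines a subvariation of $\End(\bV)$. It is generically immersive, because the Higgs fields of the $\bV_a$ are nilpotent and a nonzero nilpotent endomorphism is not central. An element of $\Gamma$ with finitely many conjugates commutes with $G^0$, so it acts trivially on this subvariation. We conclude by applying the first assertion to it.
\end{proof}

\subsection{Preliminaries on Hodge pairs and modular lines}

We treat both parts of Theorem \ref{gap} together. Fix one of the following cases, and a number $t$ in the indicated range:
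\begin{enumerate}
\item[(A)] $M$ has level one, $4/5<t\leq5/6$, and $\varepsilon=1/6$;
\item[(B)] $M$ has level two, $1/2<t\leq2/3$, and $\varepsilon=1$.
\end{enumerate}
Line bundles on $M$ have degree in $\varepsilon\bZ$. Put $\delta=-\deg(K_M+tM_\infty)$, which equals $5/6-t$ in case (A) and $2-3t$ in case (B). In both cases the range of $t$ is given by
\begin{equation}\label{range}
0\leq\delta<\varepsilon(1-t).
\end{equation}

\begin{defn}
A \emph{Hodge pair} $(Y,B)$ consists of a normal projective variety $Y$ of positive dimension, a divisor $B=\Delta+tD$, and a generically immersive variation $\bV$ defined outside $\Supp B$ and a closed subset of codimension at least two. Here $D$ is reduced and has no common component with $\Delta$. In case (A) we require that $\bV$ is quasi-unipotent, that $\Delta=\sum(1-1/k_j)\Delta_j$ with $2\leq k_j\leq5$, and that the monodromy around $\Delta_j$ has order dividing $k_j$. In case (B) we require that $\bV$ is unipotent and $\Delta=0$.
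\end{defn}

The pair is \emph{log smooth} if $Y$ is smooth, $\Supp B$ has simple normal crossings, and $\bV$ is defined on its whole complement. Every Hodge pair has a log resolution $\mu:W\to Y$ which becomes a log smooth Hodge pair $(W,B_W)$ when the exceptional divisors are added to $D$. We say that \emph{$\lambda$ descends} to $Y$ if the Griffiths class on $W$ is the pull-back of a class on $Y$, again denoted by $\lambda$. This does not depend on $W$. The pair is \emph{ample} if moreover this class is ample.

Let $\cY$ be the smooth orbifold defined by $(Y,\Delta)$ over the open set where $Y$ is locally the quotient of a manifold by a finite group with branch divisor $\Delta$. By a \emph{chart} we mean such a manifold. In a chart, $\bV$ extends across the preimage of $\Delta$ away from $D$. A modular line of the pair is a modular line of $(\cY,D)$.

\begin{lem}\label{deform}
An immersion $f:M\to\cY$ with trivial normal bundle extends to an \'etale morphism $\varphi:M\times T\to\cY$, where $T$ is a smooth quasi-projective variety. If $f$ is a modular line, one can arrange that $\varphi^*D=M_\infty\times T$. The general member of the family avoids any given closed subset of codimension at least two.
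\end{lem}

\begin{proof}
Since $H^1(M,T_M)=H^1(M,\cO_M)=0$, we have $H^1(M,f^*T_\cY)=0$. The stack of morphisms $M\to\cY$, which is algebraic \cite{Ols}, is thus smooth at $f$, and its tangent space surjects onto $H^0(M,N_f)$. Choose a smooth slice $T$ through $f$ whose tangent space maps isomorphically onto $H^0(M,N_f)$. The evaluation map is \'etale along the central fibre, hence everywhere after shrinking $T$. The second claim follows by using the automorphisms of $M$, after an \'etale base change. The third holds because $\varphi$ is quasi-finite.
\end{proof}

The vanishing of $H^1(M,\cO_M)$ also shows that an extension of trivial bundles on $M$ is trivial. We will use this without comment. The following statement is the core of Theorem \ref{gap}.

\begin{prop}\label{core}
Let $(X,B)$ be a log smooth Hodge pair such that $K_X+B$ is not pseudo-effective. Then $\delta>0$ and $(X,B)$ contains a modular line.
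\end{prop}

The induction will use it through the next lemma.

\begin{lem}\label{ample}
Assume Proposition \ref{core} in dimension $n$. Let $(Y,B)$ be an ample Hodge pair of dimension $n$ with $(K_Y+B)\cdot\lambda^{n-1}<0$. Then $\delta>0$ and $(Y,B)$ contains a modular line.
\end{lem}

\begin{proof}
On a log resolution $W$ we still have $(K_W+B_W)\cdot\lambda^{n-1}<0$, so $K_W+B_W$ is not pseudo-effective. Hence $\delta>0$ and $W$ carries a family $\varphi$ of modular lines as in Lemma \ref{deform}. We must show that its general member avoids the exceptional divisors. These belong to $D_W$, so it is enough to prove that $\{c\}\times T$ dominates a divisor of $Y$ for every $c\in M_\infty$.

The pull-back of $\bV$ is a generically immersive variation on $(\bP^1-\{0,1,\infty\})\times T$. Let $\bar T$ be a simple normal crossing compactification of $T$. The Griffiths class on $\bP^1\times\bar T$ is nef and big, and it is the sum of a class from $\bP^1$ and a class $\beta$ from $\bar T$. Therefore $\beta^{n-1}>0$. By functoriality, $\beta$ and the class $\lambda$ of $Y$ have the same pull-back to a resolution of $\{c\}\times\bar T\dashrightarrow Y$. So this map is generically finite onto its image.
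\end{proof}

\subsection{Curves in a boundary divisor}

Let $(Y,B)$ be a Hodge pair of dimension $n\geq2$ and $S$ the normalization of a component of $D$. Let $\cS$ be the smooth locus of the normalization of this component in $\cY$. A point $s$ of $\cS$ singles out a branch $Z_s$ of $D$ in a chart. Wherever these branches are locally irreducible, the bundles $\cO(Z_s)$ pull back to a line bundle $N$ on $\cS$, and the other branches cut out an effective divisor $\nu$. Thus
\[D|_\cS=N+\nu.\]
Let $r_P$ be the order of the isotropy of $\cS$ along a prime divisor $P\subset S$. We also view $N$ as a $\bQ$-divisor on $S$, with coefficient along $P$ in $\frac1{r_P}\bZ$.

An effective $\bQ$-divisor $\Theta=\sum\Theta_PP$ on $S$ is called \emph{admissible} if the following holds whenever $\Theta_P<1$: the general point of $P$ maps to the orbifold locus, $D$ has normal crossings there in a chart, and
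\[\Theta_P=\begin{cases}1-1/r_P&\text{if $D$ has one branch there,}\\ 1-(1-t)/r_P&\text{if $D$ has two branches there.}\end{cases}\]

\begin{lem}\label{curves}
Assume Proposition \ref{core} in dimensions less than $n$. Assume that $\lambda$ descends to $Y$, and let $\Theta$ be admissible. Let $G$ be a general fibre of a projective morphism with connected fibres defined on $S$ (possibly $G=S$). Suppose that $g=\dim G>0$, that $\lambda|_G$ is ample, and that $(K_G+\Theta|_G)\cdot\lambda^{g-1}<0$.

Then $\delta>0$, and $G$ is covered by a family of curves whose general member $C$ avoids any given closed subset of codimension at least two and has the following properties.
\begin{enumerate}
\item If $(K_S+\Theta)\cdot C<0$, then $C$ meets no $P$ with $\Theta_P\geq1$.
\item If moreover $(K_S+\Theta)\cdot C\leq(1-t)N\cdot C\leq0$, then $N\cdot C=0$, and $C$ lifts to an immersion $f:M\to\cS$ with trivial normal bundle and $f^*\nu=M_\infty$.
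\end{enumerate}
\end{lem}

\begin{proof}
Define $B_S\leq\Theta$ as follows. In case (A), its coefficient along $P$ is $\min(\Theta_P,t)$. In case (B), it is $t$ if $\Theta_P\geq1$ or if $D$ has two branches along $P$, and $0$ otherwise.

Consider the variation $\bV_S$ given by Lemma \ref{limit} on a log resolution of $Y$. If $\Theta_P<1$ and $D$ has one branch along $P$, the construction of $\bV_S$ can be performed in a chart. So its monodromy around $P$ has order dividing $r_P$. In case (B) this monodromy is unipotent, hence trivial. The Griffiths class of $\bV_S|_G$ is a positive multiple of the ample class $\lambda|_G$, so $\bV_S|_G$ is generically immersive. Thus $(G,B_S|_G)$ is an ample Hodge pair. By Lemma \ref{ample}, $\delta>0$ and this pair contains modular lines. Let $C$ be a general one, parametrized by $\bP^1$. Then
\[(K_S+\Theta)\cdot C=\eta-\delta,\qquad\text{where }\eta=(\Theta-B_S)\cdot C\geq0.\]

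Under the hypothesis of (1), we have $\eta<\delta<1-t$. A divisor with $\Theta_P\geq1$ meeting $C$ would contribute at least $1-t$ to $\eta$. This proves (1). Under the hypothesis of (2), we also have, by \eqref{range},
\begin{equation}\label{budget}
\eta-(1-t)N\cdot C\leq\delta<\varepsilon(1-t),\qquad N\cdot C\leq0.
\end{equation}
We claim that $\eta=0$.

In case (A), a coefficient $\Theta_P>t$ is at least $5/6$, so it would contribute at least $\delta$ to $\eta$. This is excluded.

In case (B), a divisor with one branch and $r_P\geq2$ would contribute at least $1/2>\delta$. So $\eta=(1-t)\sum(1-1/r_i)$, where $r_1,r_2,r_3$ are the isotropy orders at the three cusps of $C$. Now \eqref{budget} reads $\sum(1-1/r_i)-N\cdot C<1$. At most one $r_i$ exceeds $1$; suppose that $r_1>1$. The isotropy group acts faithfully on $N$ at that cusp, for an element acting trivially would be a reflection of the chart, whereas $\Delta=0$. Hence $N\cdot C\in\frac1{r_1}\bZ$ is not an integer. So $N\cdot C\leq-1/r_1$, a contradiction.

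Thus $\Theta=B_S$ near $C$. Consequently the orbifold of the pair $(G,B_S|_G)$ coincides near $C$ with a general fibre of $\cS$, and the cusps of $C$ are cut out by $\nu$. This gives $f$. Finally $N\cdot C\in\varepsilon\bZ$, and \eqref{budget} forces $N\cdot C=0$.
\end{proof}

The inequality $N\cdot C\leq0$ will come from the following variant of the results of \cite{Nori,NR}.

\begin{lem}\label{nori}
Assume that, away from a closed subset of $S$ of codimension at least two, the line bundle $N$ is defined and the local monodromy groups of $\bV$ in the charts are abelian. Assume that the monodromy $\sigma$ around the image of $S$ has infinitely many conjugates in the monodromy group $\Gamma$. Then $N\cdot C\leq0$ for the general member $C$ of any covering family of complete curves in $S$ that avoid this subset.
\end{lem}

\begin{proof}
The group $\Gamma$ is finitely generated and linear, hence residually finite. It therefore has finite quotients in which the conjugacy class of $\sigma$ has arbitrarily large cardinality $d$. The action by conjugation on this class defines a connected normal finite cover $Y'\to Y$ of degree $d$.

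Let $s\in\cS$. The monodromy around the branch $Z_s$ is a conjugate of $\sigma$ which is invariant under the local monodromy group. It thus defines a lifting to $Y'$ of a dense open subset of the chart, and this lifting extends to the chart by Riemann's extension theorem. These liftings are canonical, so they are compatible along $\cS$.

Let $A$ be an ample Cartier divisor on $Y$. Through the liftings, a nonzero section of $mA$ on $Y'$ gives nonzero sections on the charts. If they vanish to order exactly $k$ along the branches $Z_s$, their leading terms glue to a nonzero section of $mA-kN$ on $\cS$. Filtering by $k$, we get
\[h^0(Y',mA)\leq\sum_{k\geq0}h^0\big(S,\lfloor mA-kN\rfloor\big).\]
Suppose that $N\cdot C>0$. Then the terms with $k>m(A\cdot C)/(N\cdot C)$ vanish, and the others are uniformly $O(m^{n-1})$. So the right-hand side is $O(m^n)$, with a constant independent of $d$. The left-hand side is asymptotic to $d\,A^nm^n/n!$. This is absurd for large $d$.
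\end{proof}

\subsection{Proof of Theorem \ref{gap}}

\begin{proof}[Proof of Proposition \ref{core}]
We argue by induction on $n=\dim X$.

Let $n=1$. We have $\deg(K_X+\Delta+tD)<0$, while $\deg(K_X+\Delta+D)>0$ by Lemma \ref{BCorb}. So $X=\bP^1$ and $D\neq0$. In case (B), $D$ consists of exactly three points, since $4t>2$. In case (A), $D$ is a single point, since $3t>2$ and $2t+1/2>2$. Then $1<\deg\Delta<6/5$, which forces the orders $(2,3)$. In both cases the pair is $(M,M_\infty)$, and $\delta>0$.

Let $n\geq2$. The pair $(X,B)$ is log smooth with coefficients at most $t$, so all its log discrepancies are at least $1-t$. By \cite[Corollary 1.3.3]{BCHM}, there is a $(K_X+B)$-minimal model program ending with a Mori fibre space. All its models are $\bQ$-factorial Hodge pairs with log discrepancies at least $1-t$. As long as $\lambda$ vanishes on the contracted rays, it descends to the next model by the contraction theorem. Being nef and big, it is positive on the last ray.

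Stop at the first ray on which $\lambda$ is positive, and denote its contraction by $(X_1,B_1)\to Z$, with $B_1=\Delta_1+tD_1$. Both $\lambda$ and $-(K_{X_1}+B_1)$ are ample over $Z$. The map $X_1\dashrightarrow X$ is an open immersion away from a subset of codimension at least two. By Lemma \ref{deform}, it therefore suffices to prove that $\delta>0$ and to find a modular line in $X_1$.

\medskip
\emph{Step 1: the contraction is not birational.} Suppose that it is, and let $(X^+,B^+)$ be the result of the divisorial contraction or of the flip. Let $Y$ be the normalized graph of $X_1\dashrightarrow X^+$ and $q:Y\to X^+$ the projection. Then $q$ is not an isomorphism, and $\lambda$ descends to a $q$-ample class on $Y$. Represent it by a $\bQ$-divisor. By the negativity lemma,
\[E:=q^*q_*\lambda-\lambda=\sum e_iE_i\neq0,\qquad e_i>0,\]
where the $E_i$ are all the $q$-exceptional divisors. We make $Y$ a Hodge pair by adding the $E_i$ to $D$. Let $a_i\geq1-t$ be the log discrepancy of $E_i$ with respect to $(X^+,B^+)$. Number the divisors so that $c=a_1/e_1$ is the largest of the ratios $a_i/e_i$, and put
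\[\Xi=q_*^{-1}B^++\sum(1-a_i+ce_i)E_i.\]
Then $K_Y+\Xi=q^*(K_{X^+}+B^+)+cE$. The coefficient of $E_1$ in $\Xi$ is $1$, that of every $E_i$ is at least $1$, and all nonzero coefficients are at least $1/2$. Let $S$ be the normalization of $E_1$, and define the different $\Theta\geq0$ by $(K_Y+\Xi)|_S=K_S+\Theta$.

The divisor $\Theta$ is admissible, by the description of the different in codimension two \cite[3.35--3.36 and \S4.1]{Kol13}. Indeed, let $\Theta_P<1$. Then $(Y,\Xi)$ is plt at the general point of the image of $P$. There $Y$ is a cyclic quotient of a manifold, of order $r$ and unramified in codimension one, in which the preimage of $E_1$ is smooth. Moreover
\[\Theta_P=1-\frac1r+\frac1r\sum\xi_jl_j,\]
where the $\xi_j$ are the coefficients of the other branches of the preimage of $\Xi$, and the $l_j$ are their intersection multiplicities with the preimage of $E_1$. Since $\xi_j\geq1/2$, there is at most one such branch. It is smooth and transverse, and its coefficient is $t$ or $1-1/k$. In the last case, a $k$-th root of its equation gives a chart with $r_P=rk$. In all cases $\Theta_P$ has the required value.

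Let $G$ be a general fibre of the Stein factorization of $S\to X^+$. Then $\lambda|_G$ is ample and $K_G+\Theta|_G\equiv-c\lambda|_G$. Let $C$ be as in Lemma \ref{curves}. By part (1) of that lemma, $C$ meets no other $E_i$, and $E_1$ is unibranch along $C$. Hence
\[0>(K_S+\Theta)\cdot C=cE\cdot C=a_1\,N\cdot C.\]
So $N\cdot C<0$. But $a_1\geq1-t$, so part (2) applies and gives $N\cdot C=0$. This is a contradiction.

\medskip
\emph{Step 2: the case $0<\dim Z<n$.} A general fibre $F$ is an ample Hodge pair with $-(K_F+B_1|_F)$ ample. By Lemma \ref{ample}, $\delta>0$ and $F$ contains modular lines. The normal bundle of $F$ is trivial, so a general one is a modular line of $X_1$.

\medskip
\emph{Step 3: the case where $Z$ is a point.} Now $\lambda$ and $-(K_{X_1}+B_1)$ are ample. In particular $K_{X_1}+\Delta_1$ is not big. By Lemma \ref{BCorb}, the monodromy around some component of $D_1$ has infinitely many conjugates. Let $S$ be the normalization of this component.

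The pair $(X_1,\Delta_1)$ is klt with standard coefficients, so it is an orbifold outside a subset of codimension at least three \cite[\S2.2]{CGG}. The log discrepancies of $tD_1$ in a chart are still at least $1-t$ \cite[proof of Proposition 5.20]{KM}. Consider a subvariety of codimension two of a chart along which $D_1$ has multiplicity $m\geq2$. Blowing it up gives $2-tm\geq1-t$, so $m=2$. At its general point, $D_1$ thus has an equation
\[y^2=x^{k+1},\qquad k\geq1.\]

We check that the local monodromy group is abelian there. If $k\geq2$, the blow-up with weights $(2,3)$ has log discrepancy $5-6t$. In case (A) this is less than $1-t$. So $k=1$ and the local fundamental group is abelian. In case (B), recall that the local fundamental group is generated by two meridians $\sigma_1,\sigma_2$, that $(\sigma_1\sigma_2)^{k+1}$ is central, and that $\sigma_1\sigma_2$ is the class of a loop around the origin in a transverse line. The monodromy of $\sigma_1\sigma_2$ is therefore unipotent, and so it is a polynomial in its $(k+1)$-th power. Hence it is central, and the monodromies of $\sigma_1$ and $\sigma_2$ commute. Lemma \ref{nori} thus applies to $S$ in both cases.

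Let $\kappa$ be the conductor divisor of the branches $Z_s$ on $\cS$. Adjunction in the charts gives
\[(K_{X_1}+B_1)|_\cS=(K_\cS+\kappa-N)+t(N+\nu).\]
Define $\Theta$ on $S$ by requiring that $K_S+\Theta$ pull back to $K_\cS+\kappa+t\nu$. Where $k\geq2$, the multiplicity of $\kappa+t\nu$ is at least $2t>1$, so $\Theta_P>1$. Hence $\Theta$ is admissible, and
\[K_S+\Theta=(K_{X_1}+B_1)|_S+(1-t)N.\]
Lemma \ref{nori}, applied to complete intersection curves, gives $N\cdot\lambda^{n-2}\leq0$. So $(K_S+\Theta)\cdot\lambda^{n-2}<0$, and Lemma \ref{curves} applies with $G=S$. We get $\delta>0$ and a covering family of curves $C$. By Lemma \ref{nori} again,
\[(K_S+\Theta)\cdot C<(1-t)N\cdot C\leq0.\]
Therefore $N\cdot C=0$, and $C$ lifts to an immersion $f:M\to\cS$ with trivial normal bundle and $f^*\nu=M_\infty$.

Along $f$, the map from $\cS$ to the orbifold $\cX_1$ of $(X_1,\Delta_1)$ is an immersion with normal bundle $N$. A line bundle of degree zero on $M$ is trivial. So $M\to\cX_1$ is an immersion with trivial normal bundle. By Lemma \ref{deform}, it has small deformations $f'$ of the same kind which are not contained in $D_1$. The effective divisor $f'^*D_1$ has degree $\deg f^*(N+\nu)=\deg M_\infty$. It contains a point near each point of $M_\infty$, cut out by the second branch of $D_1$, and so it contains nothing else. After an automorphism of $M$, the map $f'$ is a modular line.
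\end{proof}

\textit{End of the proof of Theorem \ref{gap}.}
In case (A) we may assume that the variation is quasi-unipotent, by Lemma \ref{qu}. Let $t_0=5/6$ in case (A) and $t_0=2/3$ in case (B). For $t=t_0$ we have $\delta=0$, so $K_X+\Delta+t_0D$ is pseudo-effective by Proposition \ref{core}. Since $K_X+\Delta+D$ is big by Lemma \ref{BCorb}, we get $\tau\leq t_0$. If there is no modular line, the same argument works for every $t$ in the allowed range, and gives $\tau\leq4/5$, respectively $\tau\leq1/2$. If there is one, it moves in a covering family on which $K_X+\Delta+tD$ has negative degree for $t<t_0$. Then $\tau=t_0$. \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{covers}}

By \cite{BC}, $X$ is Moishezon. Bigness is preserved by birational push-forward, so we may assume that $X$ is projective and that $D$ has simple normal crossings.

A map from the level one curve $M$ to a manifold factors through $\bP^1$, so it is not an immersion at the orbifold points. Thus (2) follows from Theorem \ref{gap}(A) with $\Delta=0$. Assertion (3) follows from Theorem \ref{gap}(B).

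For (1), extend $\bV$ across the components with $m_i=1$, and put those with $2\leq m_i\leq5$ in $\Delta$. By Theorem \ref{gap}(A), the divisor $K_X+\sum\min(5/6,1-1/m_i)D_i$ is pseudo-effective. By Lemma \ref{BCorb}, $K_X+\sum(1-1/m_i)D_i$ is big. A convex combination with a small positive weight on the second divisor is big, and its coefficients are at most $\min(t,1-1/m_i)$. This proves (1). Optimality was checked in Remarks \ref{remarks}.

In Corollary \ref{covers}, the divisor $K_{X'}+(\pi^*D)_{\mathrm{red}}-\pi^*(K_X+D)$ is effective by the logarithmic ramification formula. Hence so is $K_{X'}-\pi^*(K_X+(1-1/e)D)$. Now
\[K_X+\big(1-\tfrac1e\big)D=\big(1-\tfrac5e\big)(K_X+D)+\tfrac5e\big(K_X+\tfrac45D\big),\]
and the last term is pseudo-effective. The volume bound follows. In the unipotent case one uses $K_X+\frac23D$ in the same way. \qed

\section{Appendix}

The following reduction uses Mochizuki's method of perturbing parabolic weights.

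\begin{lem}\label{qu}
Let $E$ be a simple normal crossing divisor on a smooth projective variety $W$, and $\bV$ a variation on $W-E$. There is a quasi-unipotent variation $\bV'$ with the same Higgs bundle on $W-E$, such that every local monodromy of $\bV$ of finite order around a component of $E$ has the same order in $\bV'$. In particular $\bV'$ is generically immersive if $\bV$ is.
\end{lem}

\begin{proof}
By semisimplicity we may assume that $\bV$ is irreducible. Let $n=\dim W$ and fix an ample class $L$. The Hodge metric extends the graded Higgs bundle $(\bigoplus\mathcal E^p,\theta)$ to an $L$-stable parabolic Higgs bundle whose parabolic degree and parabolic number $\mathrm{ch}_2\cdot L^{n-2}$ vanish \cite[Theorem 1.4]{Moc}. (For $n=1$ the second number is taken to be zero.) Let $a$ be the vector of its weights. Keep the parabolic flags and replace $a$ by a nearby vector $a'$. Stability is preserved, being open in the weights.

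Let $\mathcal A$ be the affine space of those $a'$ that give parabolic degree zero and agree with $a$ in every rational coordinate of $a$. It is defined over $\bQ$. The function $Q(a')=\mathrm{ch}_2\cdot L^{n-2}$ is a polynomial of degree at most two with rational coefficients. By the Bogomolov--Gieseker inequality \cite[Theorem 1.7]{Moc} and the Hodge index theorem, $Q\leq0$ near $a$ in $\mathcal A$. Since $Q(a)=0$, the point $a$ lies in the critical locus of $Q|_{\mathcal A}$. This locus is an affine subspace defined over $\bQ$, on which $Q$ vanishes. Choose a rational point $a'$ of it close to $a$.

By \cite[Theorem 1.4]{Moc}, there is a pluriharmonic metric adapted to the weights $a'$, unique up to a scalar. For $|u|=1$, the automorphism acting by $u^p$ on $\mathcal E^p$ carries $\theta$ to $u^{-1}\theta$, which has the same pluriharmonic metrics. So this circle action preserves the metric. The $\mathcal E^p$ are therefore orthogonal, and we obtain a variation $\bV'$. By \cite{Sim}, the eigenvalues of its local monodromies are the numbers $\exp(\pm2\pi i a'_j)$, the sign depending on conventions, and their Jordan blocks are those of the graded residues of $\theta$. These blocks have not changed, and neither have the weights along a component with finite monodromy. The lemma follows.
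\end{proof}

\end{document}
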